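\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}

\title[Resolution for the Maxwell--Bloch system]{Soliton and breather resolution\\ for the Maxwell--Bloch system}
\author{Claude}
\date{Autonomous unpublished manuscript}

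\begin{document}

\begin{abstract}
We determine what becomes of an arbitrary pulse of finite energy sent into an inhomogeneously broadened two--level absorber. In every cone of positive velocities, the solution of the Maxwell--Bloch system splits, strongly in $L^2$, into a countable sum of multisolitons with distinct velocities. These are traveling breathers when the eigenvalues are simple, and solitons for generic pulses. No decay and no spectral condition is assumed. The energy left over is the mass of a singular measure attached to the pulse. It vanishes for exponentially decaying pulses and for generic pulses, which proves self--induced transparency for them. It is positive on a dense set, so that some pulses contain no soliton and are nevertheless never absorbed.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem of long--distance dynamics for the Maxwell--Bloch system}

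The Maxwell--Bloch system describes light traveling through a medium of two--level atoms. McCall and Hahn \cite{MH69} discovered that a strong enough pulse is not absorbed by such a medium: it reorganizes into hyperbolic secant pulses, which propagate without loss. This is self--induced transparency. Multisolitons and breathers are described by Lamb in \cite{La71}, and the system was integrated by Ablowitz, Kaup and Newell \cite{AKN74}; see also \cite{Ka77}, \cite{GZM85}. The accepted picture is that a pulse splits into solitons and breathers, attached to the eigenvalues of a Zakharov--Shabat operator, and leaves the rest of its energy in the medium.

In these works the picture is read off from the scattering data of a rapidly decaying pulse with finitely many eigenvalues and no spectral singularity. Such spectral conditions can fail even in the Schwartz class \cite{Zh89}. Later rigorous work includes a Riemann--Hilbert formulation of the mixed problem \cite{Ko13}, a well--posedness theory \cite{BPZ24}, and asymptotics near the light cone when there is neither broadening nor solitons \cite{LM24}. We know of no resolution theorem for pulses of finite energy, nor of one for compactly supported pulses that is free of spectral hypotheses.

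Meanwhile, explicit formulas on the Hardy space have led to resolution theorems for the half--wave maps equation \cite{GL24}, the Benjamin--Ono equation \cite{GaGM26}, \cite{GaG26}, and the cubic Szeg\H{o} equation \cite{GG26}. We take our strategy from the last paper, by G\'erard and Grellier. In a moving frame, only the eigenvalues with the velocity of that frame survive in the weak limit, and together they form a traveling breather. A trace formula then shows that these breathers exhaust the norm, so that the convergence is strong. The Szeg\H{o} equation has no radiation. In the Maxwell--Bloch system there is radiation, but it is absorbed, and we show that the same strategy applies. The new feature is a third term in the trace formula, which belongs neither to the solitons nor to the absorbed radiation.

\subsection{The setting of the Maxwell--Bloch system}

Let $z\ge0$ be the depth in the medium, $t\ge 0$ the retarded time, and $s\in\R$ the detuning of an atom. The field $q(z,t)\in \C$, the polarization $P(z,t,s)\in\C$ and the inversion $D(z,t,s)\in\R$ satisfy
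\begin{equation}\label{MB}
\partial_zq=-\int_\R P\,g(s)\,ds,\qquad \partial_tP=isP-qD,\qquad \partial_tD=4\Re(\bar qP).
\end{equation}
The atoms are in their ground state before the pulse $q_0\in L^2(0,\infty)$ arrives:
\begin{equation}\label{data}
q(0,t)=q_0(t),\qquad P(z,0,s)=0,\qquad D(z,0,s)=-1 .
\end{equation}
This problem has a unique global solution (Proposition \ref{evol}), which we extend by $q=0$ for $t<0$. On the line shape $g$ we assume throughout that
\begin{equation}\label{G}
g\in L^1(\R),\qquad \operatorname*{ess\,inf}_I g>0\ \text{ for every compact interval } I .
\end{equation}
Gaussian and Lorentzian lines are examples. For $\la\in\C_+$ we set
\[
h(\la)=\int_\R\frac{g(s)}{s-\la}\,ds,\qquad v(\la)=\frac{\Im h(\la)}{\Im\la}=\int_\R\frac{g(s)}{|s-\la|^2}\,ds .
\]
We call $v(\la)$ the slowness of $\la$. A wave moving along $t=vz$ has velocity $1/(1+v)$ in the laboratory.

For $p\in L^2(\R)$, the Lax operator is encoded in the matrix
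\[
U_p(t,\la)=\begin{pmatrix}0&-\overline{p(t)}\\ p(t)&i\la\end{pmatrix}.
\]
For $\la\in\C_+$, the equation $\partial_t\phi=U_p\phi$ has a solution which tends to $e_1=(1,0)^\top$ at $-\infty$ and to a multiple $a_p(\la)e_1$ at $+\infty$. We shall see that $a_p$ is holomorphic and bounded by $1$, with canonical factorization
\begin{equation}\label{fact}
a_p(\la)=\prod_j\frac{\la-\la_j}{\la-\bar\la_j}\cdot
\exp\Big(i\int_\R\frac{d\sigma(s)}{s-\la}\Big)\cdot
\exp\Big(i\int_\R\frac{\ell(s)\,ds}{s-\la}\Big).
\end{equation}
Here $\sigma$ is a finite positive singular measure and $\ell=-\frac1\pi\log|a_p|\in L^1(\R)$. We call the $\la_j$ the \emph{eigenvalues} of $p$, and $\sigma$ its \emph{singular measure}. In this paper, a Blaschke product always means a product as in \eqref{fact}, with $\sum\Im\la_j<\infty$.

\begin{definition}\label{def}
A multisoliton is a solution $R\in C(\R,L^2(\R))$ of \eqref{MB} on the whole $(z,t)$ plane, with $(P,D)\to(0,-1)$ in $L^2(g\,ds)$ as $t\to-\infty$, such that $a_{R(z)}$ is a Blaschke product independent of $z$. It is a traveling breather of slowness $v$ if there are a countable set $J$, a vector $\omega\in\R^J$ and a continuous map $G:\T^J\to L^2(\R)$ such that
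\[R(z,t)=G(z\omega)(t-vz).\]
The breather is quasi--periodic if $J$ is finite.
\end{definition}

The simplest examples are the solitons of McCall and Hahn. For $\la=\xi+i\eta\in\C_+$ and $\tau,\vartheta\in\R$, they read
\begin{equation}\label{sol}
R_{\la,\tau,\vartheta}(z,t)=\frac{\eta\,\e^{i(\xi t-z\Re h(\la)+\vartheta)}}{\cosh\big(\eta(t-v(\la)z-\tau)\big)} .
\end{equation}

\subsection{Statement of the results}

\begin{theorem}\label{main}
Let $q_0\in L^2(0,\infty)$, with eigenvalues $(\la_j)$ and singular measure $\sigma$, and let $\mathcal V=\{v(\la_j)\}$. For every $v\in\mathcal V$ there is a multisoliton $R_v$, whose eigenvalues are the $\la_j$ of slowness $v$, such that the following holds. Let $\mathcal V_N$ be finite sets increasing to $\mathcal V$, and let $r_N=q-\sum_{v\in\mathcal V_N}R_v$. Then
\begin{align}
&\lim_{N\to\infty}\ \limsup_{z\to\infty}\ \|r_N(z)\|_{L^2(-\infty,Kz)}=0\qquad\text{for every }K>0,\label{cone}\\
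&\lim_{N\to\infty}\ \lim_{z\to\infty}\ \|r_N(z)\|^2_{L^2(\R)}=\sigma(\R).\label{global}
\end{align}
If the eigenvalues of slowness $v$ are simple, then $R_v$ is a traveling breather of slowness $v$. It is quasi--periodic if they are finitely many.
\end{theorem}

Thus the resolution always holds in the cones $t\le Kz$, and it holds in all of $L^2(\R)$ exactly when $\sigma=0$. Infinitely many eigenvalues, multiple eigenvalues and spectral singularities are all allowed. Theorem \ref{main2} below expresses $R_v$ in terms of $q_0$.

\begin{corollary}\label{cor}
{\rm (i)} If $q_0\in L^2(0,\infty)$ and $\e^{\ep t}q_0\in L^1$ for some $\ep>0$, then there are finitely many eigenvalues and
\[\Big\|q(z)-\sum_{v\in\mathcal V}R_v(z)\Big\|_{L^2(\R)}\to0\qquad\text{as }z\to\infty.\]
{\rm (ii)} For every $q_0$ in a dense $G_\delta$ subset of $L^2(0,\infty)$, there are real numbers $\tau_j,\vartheta_j$ such that
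\[\lim_{N\to\infty}\ \lim_{z\to\infty}\Big\|q(z)-\sum_{j\le N}R_{\la_j,\tau_j,\vartheta_j}(z)\Big\|_{L^2(\R)}=0 .\]
\end{corollary}

The accepted picture is nevertheless false for some pulses.

\begin{theorem}\label{anom}
The pulses with $\sigma\neq0$ are dense in $L^2(0,\infty)$. Moreover, given $\mathcal E>0$ and $\ep>0$, there is a smooth pulse without eigenvalues such that, for every line shape $g$,
\[\mathcal E\le\|q(z)\|_{L^2}^2\le\mathcal E+\ep\qquad\text{for all } z\ge0 .\]
\end{theorem}

\begin{remark}
If $g$ vanishes on a set of positive measure, the last term of \eqref{energy} below need not tend to $0$, and radiation persists. We do not treat this case, nor the sharp line $g=\delta_0$. When $\sigma\ne0$, we find the energy of the remainder and show that it escapes to $t\gg z$, but we do not describe its shape.
\end{remark}

\subsection{Organization of the paper}

Section \ref{s2} gives the trace formula and the evolution of the spectral data for $L^2$ pulses. For decaying pulses these are classical \cite{AKN74}, \cite{Ka77}. That general inner factors occur for square summable data was shown by Tsai \cite{Ts05} in a discrete setting. Section \ref{s3} contains a rigidity lemma, the construction of multisolitons by the dressing method \cite{ZS79}, and a compactness lemma. The results are proved in Section \ref{s4}. There we identify weak limits by passing to the limit in the relation which couples the two Jost solutions at the eigenvalues. This device is due to Eckhardt and Teschl \cite{ET16}, who used it for entire functions. We use freely the factorization theory of $H^\infty(\C_+)$, for which see \cite[Chapter II]{Gar07}.

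\section{Explicit formula}\label{s2}

\begin{lemma}\label{jost}
Let $p\in L^2(\R)$, $\la\in\C_+$ and $y=\Im\la$. The equations
\begin{equation}\label{ode}
\partial_t\phi=U_p\phi,\qquad\partial_t\psi=(U_p-i\la)\psi
\end{equation}
have bounded solutions $\phi_p,\psi_p$, holomorphic in $\la$, with $\phi_p\to e_1$ as $t\to-\infty$ and $\psi_p\to e_2=(0,1)^\top$ as $t\to+\infty$. They never vanish, and every bounded solution is a multiple of $\phi_p$, respectively $\psi_p$. They satisfy
\begin{equation}\label{est}
\begin{gathered}
|\phi_p|,\,|\psi_p|\le1,\qquad |\phi_{p,2}|,\,|\psi_{p,1}|\le\frac{\|p\|_{L^2}}{\sqrt{2y}},\\
|1-\phi_{p,1}(t)|\le\frac1y\int_{-\infty}^t|p|^2,\qquad|1-\psi_{p,2}(t)|\le\frac1y\int_t^\infty|p|^2 .
\end{gathered}
\end{equation}
As $t\to+\infty$, $\phi_p\to a_pe_1$ locally uniformly in $\la$, where $a_p$ is the determinant of $M_p:=(\phi_p,\psi_p)$. Finally, \eqref{fact} holds, and
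\begin{equation}\label{trace}
\|p\|_{L^2}^2=2\sum_j\Im\la_j+\sigma(\R)+\int_\R\ell(s)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Consider the system
\begin{equation}\label{volt}
\phi_1(t)=1-\int_{-\infty}^t\bar p\,\phi_2,\qquad\phi_2(t)=\int_{-\infty}^t\e^{i\la(t-\tau)}p(\tau)\phi_1(\tau)\,d\tau .
\end{equation}
By Young's inequality, it is a contraction for $\phi_1\in L^\infty(-\infty,t_0)$ as soon as $\int_{-\infty}^{t_0}|p|^2<y$. We extend the solution to $\R$ by \eqref{ode}. Since $\partial_t|\phi|^2=-2y|\phi_2|^2$, we have $|\phi|\le1$. Then \eqref{volt} gives the estimates on $\phi$ and its limit at $+\infty$. The argument for $\psi$ is symmetric. The determinant of $M_p$ is independent of $t$, and we compute it at $+\infty$. Two solutions of the first equation have determinant $C\e^{i\la t}$, and $C=0$ if both are bounded. The same applies to the second equation.

In \eqref{volt} with $\la=iy$, the kernel $y\e^{-yt}\mathbf 1_{t>0}$ is an approximate identity and $\phi_1\to1$ uniformly as $y\to\infty$. Hence $y(1-a_p(iy))\to\|p\|_{L^2}^2$. The canonical factorization gives, with $d\mu=d\sigma+\ell\,ds$ and some $\beta\ge0$,
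\[
-y\log|a_p(iy)|=\sum_jy\log\Big|\frac{iy-\bar\la_j}{iy-\la_j}\Big|+\int_\R\frac{y^2\,d\mu(s)}{s^2+y^2}+\beta y^2 .
\]
All terms are nonnegative, and the $j$-th one tends to $2\Im\la_j$. By Fatou's lemma, $\beta=0$ and the right side of \eqref{trace} is finite. The $j$-th term is at most $4\Im\la_j$ once $y\ge2\sup_k\Im\la_k$, so \eqref{trace} follows by dominated convergence. The unimodular constant in \eqref{fact} is $1$ because $a_p(iy)\to1$.
\end{proof}

Suppose now that $p=0$ for $t<0$. Let $\Phi(t,\la)$ be the solution of $\partial_t\Phi=U_p\Phi$ with $\Phi(0)=I$. It is entire in $\la$ and unitary for real $\la$. For $t\ge0$ and $\la\in\C_+$ it is a contraction, and $\phi_p=\Phi e_1$. We write $\psi_p(0,\la)=(b_p,a_p)^\top$. In particular, $a_p$ and $b_p$ have no common zero in $\C_+$. For $t\ge0$,
\begin{equation}\label{link}
\psi_p=a_p\,\tilde\phi+b_p\,\e^{-i\la t}\phi_p,\qquad\tilde\phi:=\e^{-i\la t}\Phi e_2 .
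\end{equation}
The function $\tilde\phi$ is entire in $\la$, with norm $1$ on the real axis.

\begin{lemma}\label{unit}
If $p=0$ for $t<0$, then $|a_p|^2+|b_p|^2=1$ almost everywhere on $\R$.
\end{lemma}

\begin{proof}
Since $\Phi$ is unitary on $\R$, the boundary values satisfy $1\ge|\psi_p(0,s)|=|\psi_p(t,s)|\ge|\psi_{p,2}(t,s)|$. Now $\psi_{p,2}(t,\cdot)$ is the function $a$ of the potential $p\mathbf 1_{(t,\infty)}$. By \eqref{trace}, $-\int\log|\psi_p(0,s)|\,ds\le\pi\int_t^\infty|p|^2$. Let $t\to\infty$.
\end{proof}

We turn to the evolution. For real $s$, the solution of the last two equations of \eqref{MB} with \eqref{data} is
\[P=\phi_2\bar\phi_1,\qquad D=|\phi_2|^2-|\phi_1|^2,\qquad\text{where }\phi=\Phi(z,t,s)e_1\]
and $\Phi(z,\cdot,\cdot)$ is associated with $q(z)$. For the proof of Theorem \ref{anom}, it is useful to replace $g\,ds$ by any finite positive measure $\nu$, in \eqref{MB} and in the definition of $h$, and to allow $z<0$. We write $a(z),b(z)$ for $a_{q(z)},b_{q(z)}$, and $a_0,b_0$ when $z=0$.

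\begin{proposition}\label{evol}
Problem \eqref{MB}--\eqref{data} has a unique solution $q\in C(\R,L^2(0,\infty))$. For every $z\in\R$ there is $w\in L^\infty(\nu)$, with values between $0$ and $z$, such that
\begin{equation}\label{ab}
a(z)=\kappa\,a_0,\qquad b(z)=\kappa\,\e^{izh}b_0,\qquad\kappa(\la)=\exp\Big(-i\int_\R\frac{w(s)\,d\nu(s)}{s-\la}\Big).
\end{equation}
\end{proposition}

\begin{proof}
For real $s$, Duhamel's formula and unitarity show that the vectors $\phi(t,s)$ of two potentials $p,p'$ differ by at most $\int_0^t|p-p'|$. So $q\mapsto\int\phi_2\bar\phi_1\,d\nu$ is globally Lipschitz on $L^2(0,T)$, and there is a unique solution in $C^1(\R,L^2(0,T))$ for every $T$. From $\partial_t|\phi_2|^2=2\Re(\bar qP)$ we get
\[
\frac d{dz}\int_0^T|q|^2\,dt=-\int_\R|\phi_2(z,T,s)|^2\,d\nu(s)\in[-\nu(\R),0].
\]
Thus $q(z)\in L^2(0,\infty)$ is weakly continuous with continuous norm, hence continuous.

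Let $E=\diag(0,1)$ and $\rho(z,t,s)=\phi\phi^*$. For $\la\in\C_+$ set
\[V(z,t,\la)=i\int_\R\frac{\rho(z,t,s)}{s-\la}\,d\nu(s).\]
Since $\partial_t\rho=[U_q(s),\rho]$ and $U_q(s)=U_q(\la)+i(s-\la)E$, we have
\begin{equation}\label{zc}
\partial_tV-[U_q(\la),V]=-\int_\R[E,\rho]\,d\nu .
\end{equation}
The first equation of \eqref{MB} says that the right side equals $\partial_zU_q$. Therefore $\partial_t(\Phi^{-1}V\Phi)=\Phi^{-1}\partial_zU_q\,\Phi=\partial_t(\Phi^{-1}\partial_z\Phi)$. As $V=ih\diag(1,0)$ at $t=0$, we obtain $\partial_z\Phi=V\Phi-ih\,\Phi\diag(1,0)$. At $t=T$, the first row of this identity reads
\[
\partial_z\Phi_{11}=(V_{11}-ih)\Phi_{11}+V_{12}\Phi_{21},\qquad\partial_z\Phi_{12}=V_{11}\Phi_{12}+V_{12}\Phi_{22},
\]
where $V_{11}-ih=-i\int|\phi_2|^2(s-\la)^{-1}d\nu$ and $\|V\|\le\nu(\R)/\Im\la$.

Let $T\to\infty$. The entries $\Phi_{21},\Phi_{22}$ are bounded by $1$ and tend to $0$ for each $z$, by the second row of \eqref{ode}. Also $\Phi_{11}\to a(z)$ and $\Phi_{12}\to-b(z)$, because $\psi(0)=\adj(\Phi(T))\psi(T)$. Solve the two scalar equations above by Duhamel's formula, and let $w$ be a weak--$*$ limit point in $L^\infty(\nu)$ of $\int_0^z|\phi_2(z',T,\cdot)|^2dz'$. Dominated convergence gives \eqref{ab}.
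\end{proof}

We return to $d\nu=g\,ds$. If $B$ is a Blaschke product, we write $f\equiv f'$ (mod $B$) when $(f-f')/B$ is holomorphic near every zero of $B$. Let $B$ and $S$ be the first two factors of $a_0$ in \eqref{fact}, and set
\[m=\frac{b_0}{a_0},\qquad\Gamma=Bm .\]
The function $\Gamma$ is holomorphic in $\C_+$ and does not vanish at the zeros of $B$.

\begin{corollary}\label{explicit}
For $z\ge0$, $a(z)$ has the inner factor $BS$, and $|a(z)|\ge|a_0|$ in $\C_+$. We have
\begin{equation}\label{energy}
\|q(z)\|_{L^2}^2=2\sum_j\Im\la_j+\sigma(\R)+\frac1{2\pi}\int_\R\log\big(1+|m|^2\e^{-2\pi zg}\big)\,ds .
\end{equation}
As $z\to\infty$, the integral tends to $0$ and $a(z)\to BS$ locally uniformly in $\C_+$. For $t\ge0$,
\begin{equation}\label{formula}
\frac{\psi_{q(z)}}{a(z)}=\tilde\phi+m\,\e^{izh-i\la t}\phi_{q(z)} ,
\end{equation}
and consequently
\begin{equation}\label{coupling}
\frac B{a(z)}\,\psi_{q(z)}\equiv\Gamma\,\e^{izh-i\la t}\phi_{q(z)}\pmod B .
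\end{equation}
\end{corollary}

\begin{proof}
The function $\kappa$ is outer and $|\kappa|\ge1$, since $0\le wg\in L^1$. On the real axis, $|b(z)/a(z)|=|m|\e^{-\pi zg}$. By Lemma \ref{unit}, the function $\ell$ of $q(z)$ is therefore $\frac1{2\pi}\log(1+|m|^2\e^{-2\pi zg})$. It decreases to $0$ almost everywhere, hence in $L^1$. The assertions now follow from \eqref{fact}, \eqref{trace} and \eqref{link}.
\end{proof}

The role of the slowness comes from the identity
\begin{equation}\label{mod}
|\e^{izh-i\la t}|=\e^{(t-v(\la)z)\Im\la}.
\end{equation}

\section{Preliminary results}\label{s3}

\begin{lemma}\label{limit}
Let $p_n\wto p$ in $L^2(\R)$. Along a subsequence,
\[M_{p_n}\to M_p\diag(\theta_-,\theta_+)\qquad\text{locally uniformly on }\R\times\C_+,\]
where $\theta_\pm(\la)$ are holomorphic, bounded by $1$, and $\theta_\pm(iy)\to1$ as $y\to\infty$. In particular $a_{p_n}\to\theta_-\theta_+a_p$. If this limit is a Blaschke product, so are $\theta_-$, $\theta_+$ and $a_p$. If $p_n\to p$ strongly, then $\theta_\pm=1$.
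\end{lemma}

\begin{proof}
The matrices $M_{p_n}$ are bounded, holomorphic in $\la$, and locally equicontinuous in $t$ by \eqref{ode}. The columns of a limit are bounded solutions of \eqref{ode} for $p$. By Lemma \ref{jost} they equal $\theta_-\phi_p$ and $\theta_+\psi_p$. The properties of $\theta_\pm$, including the last assertion, follow from \eqref{est} by letting $n\to\infty$ and then $t\to\mp\infty$ or $t\to\pm\infty$, according to the end at which the column is normalized. If three functions bounded by $1$ multiply to a Blaschke product, none of them has a nontrivial outer or singular factor.
\end{proof}

For $M=(\phi,\psi)$ and $M'=(\phi',\psi')$, we have
\begin{equation}\label{adj}
M\adj M'=\phi\,(\psi_2',-\psi_1')-\psi\,(\phi_2',-\phi_1').
\end{equation}
Hence $M\adj M'\equiv0$ at a zero of $B$ in each of the following three cases:
\begin{equation}\label{cases}
\psi\equiv\gamma\phi\text{ and }\psi'\equiv\gamma\phi'\text{ with the same }\gamma;\qquad\psi\equiv\psi'\equiv0;\qquad\phi\equiv\phi'\equiv0 .
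\end{equation}

\begin{lemma}\label{rigid}
Let $M,M'$ be holomorphic $2\times2$ matrices on $\C_+$, whose columns have norm at most $1$, and which tend to $I$ as $\la=iy\to i\infty$. Assume that $\det M=\det M'=B$ is a Blaschke product and that $M\adj M'\equiv0$ {\rm(mod $B$)}. Then $M=M'$, and this matrix is unitary almost everywhere on $\R$.
\end{lemma}

\begin{proof}
On the real axis $|B|=1$, so equality holds in Hadamard's inequality and $M,M'$ are unitary. The matrix $X=M(M')^{-1}=B^{-1}M\adj M'$ has entries in $H^\infty$ and boundary values in $SU(2)$. Thus $\overline{X_{11}}=X_{22}$ and $\overline{X_{12}}=-X_{21}$ on $\R$, which forces $X$ to be constant. Finally $X(iy)\to I$.
\end{proof}

We shall also use the following elementary fact.

\begin{remark}\label{bdry}
Let $f_n,f$ be bounded holomorphic maps from $\C_+$ to $\C^2$, with boundary values of norm $1$. If $f_n\to f$ pointwise in $\C_+$, the boundary values converge weak--$*$ in $L^\infty$. Since norms are preserved, they converge in $L^2(\varrho\,ds)$ for every $0\le\varrho\in L^1$.
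\end{remark}

By the jets of a function $\gamma$ at the zeros of $B$, we mean its Taylor coefficients at each zero, of order less than the multiplicity.

\begin{proposition}\label{multi}
Let $B$ be a Blaschke product, and let $\gamma$ be holomorphic and nonzero near its zeros. There is a unique $p=Q[B,\gamma]\in L^2(\R)$ such that
\begin{equation}\label{Q}
a_p=B,\qquad\psi_p\equiv\gamma\,\e^{-i\la t}\phi_p\pmod B\quad\text{for all }t\in\R .
\end{equation}
It depends only on the jets of $\gamma$, and continuously so for the product topology. Moreover, $R(z)=Q[B,\gamma\e^{izh}]$ is a multisoliton.
\end{proposition}

\begin{proof}
By \eqref{est}, \eqref{cases} and Lemma \ref{rigid}, condition \eqref{Q} determines $M_p$, hence $p$.

\emph{Finitely many zeros.} We construct a rational matrix $M[\gamma]$, without poles in $\overline{\C_+}$, unitary on $\R$ and equal to $I$ at infinity, such that $\det M=B$ and $M\zeta\equiv0$ (mod $B$), where $\zeta=(-\gamma,1)^\top$. We start from $M=I$ and add one zero at a time. Suppose that $M$ works for $B'$, and let $B=B'\beta$ with $\beta=(\la-\mu)/(\la-\bar\mu)$. The value $u$ of $M\zeta/B'$ at $\mu$ is nonzero, because $\adj(M)M\zeta/B'=\zeta$. If $\pi_u$ is the orthogonal projector onto $\C u$, then $(I-\pi_u+\beta\pi_u)M$ works for $B$.

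The result is a smooth function of the jets of $\gamma$, including at $\gamma=0$, where $M=\diag(1,B)$. The vector $(-1,1/\gamma)^\top$ gives the same projectors. So $M$ is also a smooth function of the jets of $1/\gamma$, including at $1/\gamma=0$, where $M=\diag(B,1)$.

Now let $M=M[\gamma\e^{izh-i\la t}]$ and $W=M\diag(\e^{izh},\e^{i\la t})$. Then $W\zeta\equiv0$, with $\zeta$ independent of $(z,t)$. Thus $\partial_tW\zeta\equiv\partial_zW\zeta\equiv0$. By \eqref{cases}, $\partial_tW\,W^{-1}$ and $\partial_zW\,W^{-1}$ are holomorphic in $\C_+$.

The matrix $\partial_tW\,W^{-1}=\partial_tM\,M^{-1}+i\la MEM^{-1}$ is rational and skew--Hermitian on $\R$. By reflection, it has no pole. Writing $M=I+M_1/\la+O(\la^{-2})$, we find that it equals $i\la E+i[M_1,E]$, which is $U_R$ for some smooth function $R(z,t)$. By \eqref{mod}, $M$ tends exponentially fast to $\diag(1,B)$ as $t\to-\infty$ and to $\diag(B,1)$ as $t\to+\infty$. So $R(z)$ decays exponentially, $M=M_{R(z)}$, and $R(z)=Q[B,\gamma\e^{izh}]$.

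Next let $\rho(\la)=M(I-E)M^{-1}$, which equals $\phi\phi^*$ on $\R$, and define $V$ from $\rho$ as in Proposition \ref{evol}. Then
\[
\partial_zW\,W^{-1}-V=\partial_zM\,M^{-1}+i\int_\R\frac{\rho(\la)-\rho(s)}{s-\la}\,g(s)\,ds .
\]
The right side is rational, skew--Hermitian on $\R$, and vanishes at infinity. It has no pole in $\overline{\C_+}$, so it is zero. The compatibility of $\partial_tW=U_RW$ and $\partial_zW=VW$, together with \eqref{zc}, gives the first equation of \eqref{MB}.

\emph{The general case.} Let $p_n=Q[B_n,\gamma]$, where $B_n$ are the partial products of $B$. By \eqref{trace}, $p_n$ is bounded in $L^2$. Let $p$ be a weak limit point. Lemma \ref{limit} gives
\[\theta_-\theta_+a_p=B,\qquad\theta_+\psi_p\equiv\gamma\,\e^{-i\la t}\theta_-\phi_p\pmod B .\]
Taking determinants with $\phi_p$ and with $\psi_p$, we get $\theta_+a_p\equiv0$ and $\theta_-a_p\equiv0$. So the Blaschke products $\theta_\pm$ have no zero, and they equal $1$. Hence $p$ satisfies \eqref{Q}. By uniqueness and \eqref{trace}, the whole sequence converges to $p$, strongly. The same argument applied to $p_n=Q[B,\gamma_n]$ proves continuity with respect to the jets.

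It remains to check \eqref{MB} for $R$. The boundary values of $\phi_{R(z)}$ have norm $1$ by Lemma \ref{rigid}. They solve \eqref{ode} for almost every $s$, since the propagator between two finite times is entire in $\la$. By Remark \ref{bdry}, they tend to $e_1$ in $L^2(g\,ds)$ as $t\to-\infty$. For the same reason, at each $(z,t)$ they are the limit in $L^2(g\,ds)$ of those associated with $B_n$. We can therefore pass to the limit in the first equation of \eqref{MB}, integrated in $z$.
\end{proof}

The next lemma expresses that potentials with a given Blaschke product cannot spread out. It replaces the compactness of the breather profiles used in \cite{GG26}, which is not available when eigenvalues are multiple.

\begin{lemma}\label{compact}
Let $B$ be a Blaschke product, let $p_n\in L^2(\R)$ satisfy $a_{p_n}=B$, and let $f_n$ be bounded in $L^2(\R)$. Assume that $f_n(T_n+\cdot)\wto0$ whenever, along a subsequence, $T_n\in\R$ and $p_n(T_n+\cdot)$ has a nonzero weak limit. Then $\langle f_n,p_n\rangle\to0$.
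\end{lemma}

\begin{proof}
We may extract subsequences freely. The number $\mathcal E=\|p_n\|_{L^2}^2$ does not depend on $n$. Given $\ep>0$, choose finitely many distinct zeros $\mu_j$ of $B$, with multiplicities $d_j$, such that $2\sum d_j\Im\mu_j\ge\mathcal E-\ep$. Let $\Delta_j\subset\C_+$ be disjoint closed discs centered at $\mu_j$ and containing no other zero. Let $\mathcal C=\bigcup\partial\Delta_j$ and $y_0=\min_{\mathcal C}\Im\la$. Denote by $Z_n$ the set of times $t$ such that $\phi_{p_n,1}(t,\cdot)$ vanishes somewhere on $\mathcal C$.

Suppose that $T_n\in Z_n$ and $p_n(T_n+\cdot)\wto p$. In the notation of Lemma \ref{limit}, $\theta_-\phi_{p,1}(0,\cdot)$ vanishes somewhere on $\mathcal C$. The factor $\theta_-$ does not, as it divides $B$. So $\|p\|_{L^2}^2\ge y_0$ by \eqref{est}.

We now select successively sequences $T_n^k\in Z_n$, with $|T_n^k-T_n^l|\to\infty$ for $k\neq l$ and $p_n(T_n^k+\cdot)\wto p^k$. Since $\sum_k\|p^k\|_{L^2}^2\le\mathcal E$, the selection stops after at most $\mathcal E/y_0$ steps. At that point there is $L$ such that $Z_n\subset\bigcup_k(T_n^k-L,T_n^k+L)$ for all $n$.

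The number of zeros of $\phi_{p_n,1}(t,\cdot)$ in $\Delta_j$ is locally constant for $t\notin Z_n$. It is $0$ near $t=-\infty$ and $d_j$ near $t=+\infty$. As $n\to\infty$ and then $L\to\infty$, the functions $\phi_{p_n,1}(T_n^k-L,\cdot)$ and $\phi_{p_n,1}(T_n^k+L,\cdot)$ tend to $\theta_-^k$ and $\theta_-^ka_{p^k}$ respectively. Both limits divide $B$. By Rouch\'e's theorem, the number of zeros therefore increases across the $k$-th interval by the order of $a_{p^k}$ at $\mu_j$. These orders add up to $d_j$, and \eqref{trace} yields $\sum_k\|p^k\|_{L^2}^2\ge\mathcal E-\ep$. Hence
\[\Big\|p_n-\sum_kp^k(\cdot-T_n^k)\Big\|_{L^2}^2=\mathcal E-\sum_k\|p^k\|_{L^2}^2+o(1)\le\ep+o(1).\]
By assumption $\langle f_n,p^k(\cdot-T_n^k)\rangle\to0$ for each $k$. Thus $\limsup|\langle f_n,p_n\rangle|\le\sqrt\ep\,\sup\|f_n\|_{L^2}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s4}

We keep the notation $B,S,m,\Gamma$ of Corollary \ref{explicit}. For $v\in\mathcal V$, write $B=B_{<v}B_vB_{>v}$, where the three factors collect the zeros of slowness less than, equal to, and greater than $v$. We prove the following more precise statement.

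\begin{theorem}\label{main2}
For $v\in\mathcal V$, define the multisoliton
\[
R_v(z)=Q\big[B_v,\gamma_v\e^{izh}\big],\qquad\gamma_v=\Gamma\,\frac{B_{<v}}{B_{>v}},
\]
whose energy is $\mathcal E_v=\|R_v(z)\|_{L^2}^2=2\sum_{v(\la_j)=v}\Im\la_j$. For every finite set $F\subset\mathcal V$ and every $K>0$,
\begin{align}
\lim_{z\to\infty}\Big\|q(z)-\sum_{v\in F}R_v(z)\Big\|_{L^2(\R)}^2&=\sigma(\R)+\sum_{v\notin F}\mathcal E_v,\label{a}\\
\limsup_{z\to\infty}\Big\|q(z)-\sum_{v\in F}R_v(z)\Big\|_{L^2(-\infty,Kz)}^2&\le\sum_{v\notin F}\mathcal E_v .\label{b}
\end{align}
If the zeros of $B_v$ are simple, $R_v$ is a traveling breather of slowness $v$, with frequencies $\omega_j=h(\la_j)-v\la_j\in\R$.
\end{theorem}

Since $\sum_v\mathcal E_v<\infty$, this implies Theorem \ref{main}.

\subsection{A weak convergence result}

We first show that, in any cone $t\le Kz$, the whole singular factor is carried by $\psi$. This is the only step which needs the lower bound in \eqref{G}, rather than $g>0$ almost everywhere.

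\begin{lemma}\label{slow}
Let $z_n\to\infty$ and $0\le t_n\le Kz_n$. If $\psi_{q(z_n)}(t_n,\cdot)\to\psi$ locally uniformly in $\C_+$, then $|\psi|\le|S|$.
\end{lemma}

\begin{proof}
Let $I$ be a compact interval. Choose $x_1<\min I$ and $x_2>\max I$ such that $a_0$ has no zero on the vertical lines through $x_1,x_2$, and has nonzero vertical limits at these two points. Almost every point has these properties. By \eqref{G}, $\Im h$ is bounded below by a positive constant on $[x_1,x_2]+i(0,1]$. Hence, for small $\eta>0$,
\[v(\la)\ge K+1\qquad\text{on }\Omega=[x_1,x_2]+i(0,\eta].\]
We choose $\eta$ so that $a_0$ has no zero on the top side of $\Omega$. Then, for some $c\in(0,1]$, we have $|a(z_n)|\ge|a_0|\ge c$ and $|m|\le1/c$ on the top and lateral sides. By \eqref{mod}, $|\e^{iz_nh-i\la t_n}|\le\e^{-z_n\Im\la}$ in $\Omega$.

Formula \eqref{formula} at $(z_n,t_n)$ now gives $|\tilde\phi|\le2/c$ on these three sides. On the bottom side, $|\tilde\phi|=1$. As $\tilde\phi$ is entire, the maximum principle gives $|\tilde\phi|\le2/c$ in $\Omega$. Using \eqref{formula} again, we get, at every point of $\Omega$ where $a_0\neq0$,
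\[|\psi_{q(z_n)}(t_n,\la)|\le|a(z_n,\la)|\Big(\frac2c+|m(\la)|\,\e^{-z_n\Im\la}\Big).\]
In the limit, $|\psi|\le2|S|/c$ in $\Omega$.

Let $S_I$ be the singular inner function of the restriction of $\sigma$ to $I$. Then $\psi/S_I$ is bounded in $\Omega$. It is also bounded in $\C_+\setminus\Omega$, since this set is at positive distance from $I$. Its boundary values have norm at most $1$, so $|\psi|\le|S_I|$ in $\C_+$. Let $I$ increase to $\R$.
\end{proof}

\begin{proposition}\label{weak}
Let $v\in\mathcal V$, $z_n\to\infty$ and $T_n/z_n\to v$. Then
\[q(z_n,T_n+\cdot)-R_v(z_n,T_n+\cdot)\wto0\qquad\text{in }L^2(\R).\]
\end{proposition}

\begin{proof}
Along a subsequence, the two terms have weak limits $p$ and $p'$. Let $(\phi_n,\psi_n)$ and $(\phi_n',\psi_n')$ be their Jost matrices. By Lemma \ref{limit}, we may assume that these converge to $(\phi,\psi)$ and $(\phi',\psi')$. Fix $t\in\R$, and note that $0\le T_n+t\le(v+1)z_n$ for large $n$. We compare the two sequences
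\[
M_n=\Big(\phi_n,\frac B{a(z_n)}\psi_n\Big)\to M=\Big(\phi,\frac\psi S\Big),\qquad
M_n'=(B_{<v}\phi_n',B_{>v}\psi_n')\to M' .
\]
The limits have determinant $B$, and they tend to $I$ along the imaginary axis by \eqref{est}. Their columns have norm at most $1$; for $\psi/S$ this is Lemma \ref{slow}.

Let $\Gamma_n=\Gamma\e^{iz_nh-i\la(T_n+t)}$. By \eqref{coupling}, the second column of $M_n$ is congruent to $\Gamma_n$ times the first one, modulo $B$. By the choice of $\gamma_v$, the same holds for $M_n'$, modulo $B_v$. We examine each zero $\la_j$ of $B$, using \eqref{mod}.
\begin{itemize}
\item If $v(\la_j)=v$, then $M_n\adj M_n'\equiv0$ at $\la_j$ by \eqref{cases}, and this passes to the limit.
\item If $v(\la_j)>v$, then $\Gamma_n\to0$ uniformly near $\la_j$. So the second column of $M$ is congruent to $0$ at $\la_j$. So is that of $M'$, because of the factor $B_{>v}$.
\item If $v(\la_j)<v$, then $1/\Gamma_n\to0$ uniformly near $\la_j$. So the first column of $M$ is congruent to $0$ at $\la_j$. So is that of $M'$, because of the factor $B_{<v}$.
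\end{itemize}
Hence $M\adj M'\equiv0$ (mod $B$), and $M=M'$ by Lemma \ref{rigid}. This holds for every $t$. The common first column is then a nonzero solution of both $\partial_t\phi=U_p\phi$ and $\partial_t\phi=U_{p'}\phi$, for any $\la$ with $B(\la)\ne0$. Therefore $p=p'$.
\end{proof}

\subsection{The traveling breathers}

By uniqueness in Proposition \ref{multi}, $Q[B,\gamma](T+\cdot)=Q[B,\gamma\e^{-i\la T}]$. Thus
\[R_v(z,vz+\cdot)=Q\big[B_v,\gamma_v\e^{iz(h-v\la)}\big].\]
Let $J$ index the zeros of $B_v$, and assume that they are simple. The right side then depends only on the numbers $\gamma_v(\la_j)\e^{iz\omega_j}$, $j\in J$. The $\omega_j$ are real because $v(\la_j)=v$. For $\alpha\in\T^J$, let $G(\alpha)$ be the potential associated with the numbers $\gamma_v(\la_j)\e^{i\alpha_j}$. By Proposition \ref{multi}, $G$ is continuous, and $R_v(z,t)=G(z\omega)(t-vz)$. This proves the last assertion of Theorem \ref{main2}.

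Whatever the multiplicities, $R_v$ stays close to the ray $t=vz$ in the following sense.

\begin{lemma}\label{ray}
If $z_n\to\infty$ and $R_v(z_n,T_n+\cdot)\wto p\neq0$, then $T_n/z_n\to v$.
\end{lemma}

\begin{proof}
Suppose that $T_n\ge(v+\delta)z_n$ along a subsequence, with $\delta>0$. By \eqref{mod}, $\e^{-iz_nh+i\la T_n}\to0$ uniformly near each zero of $B_v$. Then \eqref{Q} and Lemma \ref{limit} give $\theta_-\phi_p\equiv0$ (mod $B_v$). Since $\phi_p$ never vanishes, $\theta_-\equiv0$. But $\theta_-\theta_+a_p=B_v$, so $a_p$ is a Blaschke product without zeros, and $p=0$ by \eqref{trace}. If $T_n\le(v-\delta)z_n$, we get $\theta_+\equiv0$ and the same contradiction.
\end{proof}

\subsection{Strong convergence in $L^2$}

Let $z_n\to\infty$ and $v\in\mathcal V$. We apply Lemma \ref{compact} to $p_n=R_v(z_n)$. By Lemma \ref{ray}, its hypothesis has to be checked only when $T_n/z_n\to v$. It holds for three choices of $f_n$:
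\begin{itemize}
\item $f_n=q(z_n)-R_v(z_n)$, by Proposition \ref{weak};
\item $f_n=R_{v'}(z_n)$ with $v'\ne v$, by Lemma \ref{ray} applied to $v'$;
\item $f_n=\mathbf 1_{(Kz_n,\infty)}R_v(z_n)$ with $K>v$, because $Kz_n-T_n\to\infty$.
\end{itemize}
Hence, as $z\to\infty$,
\begin{equation}\label{three}
\langle q(z),R_v(z)\rangle\to\mathcal E_v,\qquad\langle R_{v'}(z),R_v(z)\rangle\to0,\qquad\|R_v(z)\|_{L^2(Kz,\infty)}\to0 .
\end{equation}
Expanding the square, we obtain
\[\Big\|q(z)-\sum_{v\in F}R_v(z)\Big\|_{L^2(\R)}^2=\|q(z)\|_{L^2}^2-\sum_{v\in F}\mathcal E_v+o(1).\]
By \eqref{energy}, $\|q(z)\|_{L^2}^2\to\sigma(\R)+\sum_{v\in\mathcal V}\mathcal E_v$. This proves \eqref{a}.

To prove \eqref{b}, we may enlarge $K$ so that it exceeds every element of $F$. In view of \eqref{a} and the last limit in \eqref{three}, it suffices to show that
\begin{equation}\label{tail}
\liminf_{z\to\infty}\int_{Kz}^\infty|q(z,t)|^2\,dt\ge\sigma(\R).
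\end{equation}
Take a sequence $z_n\to\infty$ along which the integral tends to its lower limit $\mathcal E_*$, and such that $\psi_{q(z_n)}(Kz_n,\cdot)\to\psi$ locally uniformly. By Lemma \ref{slow} and \eqref{est},
\[1-|S(iy)|\le1-|\psi_2(iy)|\le\frac{\mathcal E_*}y .\]
As $y\to\infty$, $y(1-|S(iy)|)\to\sigma(\R)$. This gives \eqref{tail}, and Theorem \ref{main2} is proved.\qed

\subsection{Proof of Corollary \ref{cor}}

(i) Iterating \eqref{volt}, we see that $a_0(\la)-1=\int_0^\infty k(t)\e^{i\la t}dt$ with $\e^{\ep t}k\in L^1$. So $a_0$ is holomorphic for $\Im\la>-\ep$, and tends to $1$ at infinity in $\overline{\C_+}$. It has therefore finitely many zeros in $\C_+$ and no singular factor. We conclude by \eqref{a} with $F=\mathcal V$.

(ii) Suppose that $B_v$ has a single simple zero $\la_j=\xi+i\eta$. The construction in Proposition \ref{multi} gives $M_1=-2i\eta\,\pi_u$, with $u=(-\gamma,1)^\top$ and $\gamma=\gamma_v(\la_j)\e^{izh(\la_j)-i\la_jt}$. Hence $R_v=2\eta\bar\gamma/(1+|\gamma|^2)$, which is the soliton \eqref{sol} with
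\[\tau_j=-\eta^{-1}\log|\gamma_v(\la_j)|,\qquad\vartheta_j=-\arg\gamma_v(\la_j).\]
By \eqref{a}, it remains to prove that, on a dense $G_\delta$ set, $\sigma=0$ and the eigenvalues are simple with pairwise distinct slownesses.

By Lemma \ref{limit}, $(b_0,a_0)$ depends continuously on $q_0\in L^2$, locally uniformly in $\C_+$. So $\sum\Im\la_j$ is lower semicontinuous, by Hurwitz's theorem. So is $\int\ell$, by Lemma \ref{unit}, Remark \ref{bdry} and Fatou's lemma. By \eqref{trace}, $\sigma(\R)$ is upper semicontinuous. It vanishes for compactly supported pulses, hence on a dense $G_\delta$ set.

Let $\mathcal K\subset\C_+$ be compact. By Hurwitz's theorem, the pulses whose eigenvalues in $\mathcal K$ are simple, with distinct slownesses, form an open set. By Baire's theorem, it is enough to prove that this set is dense. We may start from a pulse $q_0$ vanishing on some interval $(0,\delta)$. Computing the determinant of the Jost matrix at $t=\delta$, we find, locally uniformly in $\C_+$,
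\[
a_{q_0+\ep\mathbf 1_{(0,\delta)}}=a_0-\ep\,\frac{\e^{i\la\delta}-1}{i\la}\,\psi_{q_0,1}(\delta,\la)+O(\ep^2).
\]
The coefficient of $\ep$ is nonzero at the zeros of $a_0=\psi_{q_0,2}(\delta,\cdot)$. So a zero of order $d$ splits into $d$ simple zeros for small $\ep\ne0$, and we may assume that the eigenvalues near $\mathcal K$ are simple.

Finally, multiplying the pulse by $\e^{i\xi t}$ shifts all eigenvalues by $\xi$. For $\la=x+iy$, the function $\xi\mapsto v(\la+\xi)$ is real analytic, with Fourier transform $\pi y^{-1}\hat g(k)\e^{ikx-y|k|}$. Since $\hat g\ne0$ near $k=0$, this function determines $\la$. Hence two distinct eigenvalues have distinct slownesses after any small shift $\xi\neq0$.\qed

\subsection{Proof of Theorem \ref{anom}}

We pass a given pulse through a sharp--line amplifier, a situation studied in \cite{Ma82} and \cite{LM24}. Let $p\in C_c^\infty(0,\infty)$ be nonzero. The functions $a_p,b_p$ are entire, so $p$ has no singular measure. Also $b_p$ is not identically zero. Otherwise $a_p$ would have no zero in $\C_+$ and modulus $1$ on $\R$, and \eqref{trace} would give $p=0$.

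For $\mathcal E>0$, let $p_{\mathcal E}$ be the solution given by Proposition \ref{evol} for $\nu=\delta_0$ and datum $p$, at $z=-\mathcal E$. It is smooth in $t$, by a bootstrap in the integrated form of \eqref{MB}. Here $h(\la)=-1/\la$, so \eqref{ab} gives some $w\in[-\mathcal E,0]$ with
\[a_{p_{\mathcal E}}=\e^{iw/\la}a_p,\qquad b_{p_{\mathcal E}}=\e^{i(w+\mathcal E)/\la}b_p .\]
As $\la=iy\to0$, the function $b_{p_{\mathcal E}}$ remains bounded, while $b_p$ vanishes at most to finite order. This forces $w=-\mathcal E$. Therefore $p_{\mathcal E}$ has the same eigenvalues as $p$, its singular measure is $\mathcal E\delta_0$, and $\|p_{\mathcal E}\|_{L^2}^2=\|p\|_{L^2}^2+\mathcal E$ by \eqref{trace}. Since $p_{\mathcal E}\to p$ in $L^2$ as $\mathcal E\to0$, the pulses with $\sigma\ne0$ are dense.

Now fix $\mathcal E$, and choose $p$ with $\|p\|_{L^1}<1$ and $\|p\|_{L^2}^2\le\ep$. By \eqref{volt}, $|1-a_p|\le\|p\|_{L^1}^2<1$, so there is no eigenvalue. For $q_0=p_{\mathcal E}$, formula \eqref{energy} gives $\mathcal E\le\|q(z)\|_{L^2}^2\le\mathcal E+\ep$ for all $z\ge0$ and every $g$.\qed

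\end{document}
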